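# Equations between Monoidal Contexts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that equations between string diagrams with unknown subdiagrams can be solved algorithmically at every bounded treewidth, even under monadic second-order constraints. The unknowns may be morphisms, lenses or sessions over a free symmetric monoidal category. The decidability of word equations (Makanin), trace equations (Matiyasevich) and context unification (Jeż) are special cases, and our proof uses none of these theorems. The bound on the width cannot be dropped: without it, solvability is undecidable for one equation in one unknown morphism.

## Introduction

### Solving for a Missing Process

Román's theory of monoidal contexts [Rom23, EHR23] explains how incomplete processes compose. Lenses are diagrams with holes, sessions are diagrams that send and receive, and both are combined by gluing wires. We study the converse question: can we solve for the missing parts? Given two lenses, is there a process on which they agree? Given some parties of a protocol, are there further parties that make two wirings coincide?

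### From Words and Trees to Diagrams

For one-dimensional syntax, this question has a long history. Makanin decided equations between words [Mak77], Schulz added regular constraints [Sch90], and Matiyasevich treated traces [Mat97, DMM99]. Equations between tree contexts stayed open for two decades, until Jeż decided them [Jeż19]. If contexts may copy their arguments, the problem is undecidable [Gol81].

Words, traces and trees are string diagrams of bounded treewidth. We show that bounded treewidth alone makes the problem decidable.

### Overview

Section 1 states the theorem and applies it to lenses and sessions. Sections 2 to 5 bound the size of a minimal solution. Section 2 cuts it into tiles. Section 3 shows that it has no long periodic part. Section 4 deduces that the occurrences of any tile overlap boundedly. Section 5 then describes the solution by a bounded amount of data at every scale, and shrinks it whenever two scales look alike. Section 6 proves undecidability at unbounded width.

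### Contributions

The main result is Theorem 1.3, and Corollary 1.5 is its categorical form. Theorem 6.1 shows that its hypothesis is needed. The main new tools are a Fine–Wilf lemma for diagrams (Lemma 3.2), the overlap bound (Proposition 4.1) and the rescaling argument (Proposition 5.3). Each section ends with the sources of its ideas.

## 1. Equations between Diagrams

### 1.1. Nets

We first forget directions, types and acyclicity. They will return as constraints.

**Definition 1.1** (Net). A *signature* is a finite set of generators, each with a finite list of *ports*. A *net* consists of *(i)* a finite set of *nodes*, labelled by generators; *(ii)* a set of *wires*, which are disjoint pairs of ports of these nodes; and *(iii)* a numbering of the remaining ports, called *legs*. Isomorphisms preserve all of this data. The *size* $|H|$ of a net is its number of nodes, and its *width* is the treewidth of its graph of nodes and wires.

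A set of nodes $Z$ induces a net, up to the numbering of legs, by keeping the wires with both ends in $Z$. We write $\partial Z$ for its set of legs and put $\delta Z=|\partial Z|$. Then
$$\delta(Y\cup Z)+\delta(Y\cap Z)\le\delta Y+\delta Z,\qquad \delta(Y\setminus Z)\le\delta Y+\delta Z.$$

A *map* of nets is a function on nodes that preserves labels and wires. An *occurrence* is a map that is an isomorphism onto the net induced by its image, ignoring the numbering of legs. We use two facts constantly.

- *Rigidity.* Two maps out of a connected net that agree on one node are equal.
- *Crossing.* A connected set that meets $Z$ without being contained in $Z$ contains a leg of $Z$.

### 1.2. Systems of Equations

A net with $k$ legs can be substituted for a node with $k$ ports. A net is also a relational structure on its nodes, with predicates for labels, for "port $i$ of $x$ is wired to port $j$ of $y$", and for "port $i$ of $x$ is leg $j$". A *constraint* is a monadic second-order sentence in this language.

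**Definition 1.2** (System). A *system* consists of finitely many *unknowns*, each with a list of ports and a constraint, and finitely many equations $L_e\doteq R_e$ between nets labelled by generators and unknowns. A *solution* assigns to each unknown $X$ a net $\sigma(X)$ over the generators, with one leg per port of $X$ and satisfying its constraint, such that $\sigma(L_e)\cong\sigma(R_e)$ for all $e$. Its *width* is the largest width of a value $\sigma(X)$.

**Theorem 1.3.** *Given a system and a number $w$, it is decidable whether the system has a solution of width at most $w$. If it has one, then it has one whose size is bounded by a computable function of the input.*

Fix a quantifier rank at least that of every constraint. The *type* of a net is the set of sentences of at most that rank which it satisfies.

**Lemma 1.4** (Types, [Cou90, Mak04]). *The number of types of nets with $k$ legs has a computable bound. Replacing disjoint induced subnets of a net by nets of the same types preserves its type.*

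This is the Feferman–Vaught theorem: substitution is a disjoint union followed by a quantifier-free redefinition of the relations. We also use that a constraint expressing "width at most $w$" can be computed from $w$, because the excluded minors have computably bounded size [Lag98].

### 1.3. String Diagrams, Lenses and Sessions

**Corollary 1.5.** *Let $\mathbb C$ be the free strict symmetric monoidal category over a finite polygraph. Consider finite systems of equations whose unknowns are morphisms, lenses or sessions over $\mathbb C$, of given types, and whose sides are built by composing, tensoring, filling holes and applying polar shuffles. Given such a system, with constraints, and a number $w$, it is decidable whether it has a solution of width at most $w$.*

*Proof.* Morphisms of $\mathbb C$ are acyclic diagrams up to isomorphism [JS91; Rom23, Chapter 1]. A lens with sequential holes is a tuple $(f_0,\dots,f_n)$ up to dinaturality. Gluing the $f_i$ along their memory wires gives a diagram with no directed path from the output of a hole to the input of the same or an earlier hole. Every such diagram arises in this way: place each node in the earliest $f_i$ that its dependencies allow. Dinaturality brings every tuple to this form, so the correspondence is bijective. Parallel holes are holes of tensor type, sessions are lenses, and all the operations glue wires [Rom23, Chapters 3 and 4].

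Each of these diagrams is a net together with some bare wires between points of its boundary. We try all choices of bare wires for the unknowns, check that both sides of each equation get the same bare wires, and delete these. Correct directions, correct types, acyclicity and the condition on paths are all constraints. Theorem 1.3 applies. ∎

*Remark 1.6.* The width is sometimes bounded automatically. Over generators $A\to A$, the morphisms $A\to A$ are words. Over generators $A^{\otimes n}\to A$, they are tree contexts. Traces are diagrams whose generators act on subsets of a fixed list of resources. This recovers the three classical decidability theorems, with regular constraints. It also decides equations between unrooted trees, such as the morphisms of a free symmetric polycategory.

### 1.4. Bibliography

Plump and Habel introduced graph unification with hyperedge replacement as substitution, and decided a restricted form of it [PH96]. Finite symmetries of letters, which we will have to handle, also appear in the twisted word equations of Dahmani and Guirardel [DG10]. Constraints cannot be allowed to compare sizes, since word equations with length constraints are undecidable [WL26].

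## 2. Minimal Solutions

### 2.1. Pieces and Cut Nodes

Until the end of Section 5, we fix a positive instance of Theorem 1.3. We add "width at most $w$" to every constraint. We replace each generator in the equations by an unknown constrained to be that generator. We add the equation $X\doteq X$ for every unknown.

A solution $\sigma$ determines a net $G$: the disjoint union of the nets $\sigma(L_e)$, identified with that of the nets $\sigma(R_e)$ along chosen isomorphisms. Thus $G$ is partitioned twice into copies of the values $\sigma(X)$, the *left pieces* and the *right pieces*. A *cut node* is a node that carries a leg of some piece. A connected set without cut nodes lies in one left piece and in one right piece, and it induces the same net there as in $G$.

**We fix a solution for which $|G|$ is least.** A quantity is *bounded*, or $O(1)$, if it is at most a computable function of the input and of any parameters that we name. Our goal is to show that $|G|$ is bounded.

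There are boundedly many cut nodes, so $G$ has bounded width $w'$. Let $\Delta\ge1$ bound the number of ports of a generator, and put $D=2\Delta(w'+1)$.

### 2.2. Tiles

**Definition 2.1** (Tile). An *$s$-tile* is a nonempty connected subset of $G$ with at most $s$ nodes and at most $D$ legs. An *optimal $s$-tiling* is a partition of $G$ into as few $s$-tiles as possible.

**Lemma 2.2** (Tilings). *Let $s\ge1$. The following bounds do not depend on $s$.*

1. *Every connected $Z\subseteq G$ has a partition into $O(1+\delta Z+|Z|/s)$ $s$-tiles.*
2. *A connected $Z$ with $\delta Z\le d$ and $|Z|\le ds$ meets $O_d(1)$ tiles of an optimal $s$-tiling.*
3. *The union of all such sets through a given node has $O_d(s)$ nodes.*

*Proof.* (1) Take a rooted binary tree decomposition of $Z$, and place each node at the highest bag that contains it. After adding bags, each tree vertex receives at most one node. A wire that crosses a tree edge has an end in the bag just below that edge, so at most $D/2$ wires cross it.

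Repeatedly mark a lowest vertex whose remaining subtree has at least $s$ nodes, and set that subtree aside. Mark also the vertices whose node carries a leg of $Z$. Close the marks under least common ancestors. There are now $O(1+\delta Z+|Z|/s)$ marks.

Each component of the unmarked vertices has fewer than $s$ nodes and is left by at most two tree edges, so it has at most $D$ legs. These components and the marked vertices partition $Z$. Since $Z$ is connected, each part has at most $D$ connected components, and these are tiles.

(2) At most $d$ tiles meet $Z$ without lying in it. The union of the tiles that meet $Z$ is therefore connected, with at most $2ds$ nodes and $d+dD$ legs. Retile it by (1), and use optimality.

(3) Each tile has at most $D$ neighbours. By (2), the union lies within $O_d(1)$ steps of one tile. ∎

### 2.3. Linear Systems

**Lemma 2.3.** *From $b$ one can compute $b'$ with the following property. Let $A$ be an integer matrix whose dimensions and entries are at most $b$ in absolute value. Let $x$ be a vector of natural numbers with $\|Ax\|_\infty\le b$ and $\|x\|_\infty>b'$. Then there is a nonzero vector $\xi$ of natural numbers with $A\xi=0$ and $b\xi\le x$.*

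*Proof.* The vector $x$ is a minimal solution of $Ay=Ax$ plus a sum of minimal nonzero solutions of $Ay=0$. Both kinds have computably bounded entries [Pot91]. If $x$ is large, some homogeneous summand is used $b$ times. ∎

### 2.4. Bibliography

Lemma 2.2(1) is the usual construction of a protrusion decomposition [BFL+16].

## 3. Periodicity

### 3.1. Runs

Let $N$ be a connected net whose legs are $k\ge1$ *inputs* and $k$ *outputs*, and put $\nu=|N|$. Let $\Gamma$ be the infinite net made of copies $N_j$, for $j\in\mathbb Z$, in which the outputs of $N_j$ are wired in order to the inputs of $N_{j+1}$. We write $t$ for its shift, and $N_I$ for the union of the copies indexed by $I$.

In Sections 3.1 and 3.2, constants depend only on $k$. They never depend on $\nu$.

**Definition 3.1** (Run). A *run* in a net $H$ is an injective map $\rho\colon N_I\to H$, where $I$ is a finite interval. We also write $\rho$ for its image. Its *slices* are the sets $\rho(N_j)$, and its *length* is $|I|$. It is *maximal* if it does not extend to a run on a larger interval.

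Slices are connected, so crossing gives the following estimate.

> (∗) A set with at most $2k$ legs and at most $j\nu$ nodes meets at most $j+2k$ slices of a run.

**Lemma 3.2** (Fine–Wilf for nets). *There is a computable $\ell=\ell(k)>2k$ such that every run in $\Gamma$ of length greater than $\ell$ extends to an automorphism of $\Gamma$. For every automorphism $g$, there are a sign $\varepsilon$ and an integer $a$ such that $gt^{k!}=t^{\varepsilon k!}g$ and each $g(N_j)$ lies within $O(1)$ slices of $N_{a+\varepsilon j}$.*

*Proof.* By rigidity, it suffices to extend a run $f\colon N_{[0,\ell]}\to\Gamma$. The constants below do not depend on $\ell$, which we choose last.

*Position.* For $i\le j$, the connected set $Z=f(N_{[i,j]})$ meets an interval of slices. This interval has $j-i+O(1)$ elements, by (∗) and by counting nodes. Both of its extreme slices contain a leg of $Z$, and the legs of $Z$ lie in $f(N_i)\cup f(N_j)$. So, if $p_j$ is the index of a slice met by $f(N_j)$, then $|p_j-p_i|=j-i+O(1)$. Comparing $p_j$ with $p_0$ and $p_\ell$ gives
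$$p_j=p_0+\varepsilon j+O(1).$$
The image of $f$ meets every slice between $p_0$ and $p_\ell$, and it has legs only near these two. It therefore contains all of these slices, except for $O(1)$ at each end.

*Canonical halves.* A *left half* is a set $B\subseteq\Gamma$ that differs finitely from $N_{<0}$. Its *volume* is $|B\setminus N_{<0}|-|N_{<0}\setminus B|$. It is *tight* if $\delta B$ is least among left halves, and then $1\le\delta B\le k$. Tight left halves are closed under finite unions, by submodularity.

A tight half and its complement are both connected, since moving a finite component to the other side would lower $\delta$. At most $k$ slices meet both. Hence the legs of a tight left half of volume $x$ lie within $O(1)$ slices of $x/\nu$.

Let $B^+(x)$ be the union of the tight left halves of volume at most $x$. By shifting, one of these has volume greater than $x-\nu$, and it contains all those of volume less than $x-O(\nu)$. So only the finitely many tight halves with legs near $x/\nu$ matter. Thus $B^+(x)$ is tight and has its legs there.

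A *right half* is the complement of a left half, and has the opposite volume. Define $B^-(x)$ in the same way from right halves. Then $B^{\pm}(x+\nu)=t^{\pm1}B^{\pm}(x)$.

*Transport.* Away from its ends, $f$ identifies two long parts of $\Gamma$. It therefore gives a bijection from the left halves with legs near the middle of its domain to the halves with legs near the middle of its image. These are left halves if $\varepsilon=1$, and right halves if $\varepsilon=-1$. The bijection preserves $\delta$ and adds a constant $x_0$ to volumes. For $\ell$ large, $x=\lfloor\ell/2\rfloor\nu$ and $0\le j\le k$, we get
$$f\big(t^j\,\partial B^+(x)\big)=t^{\varepsilon j}\,\partial B^{\varepsilon}(x+x_0).$$
The $k+1$ maps $t^{-\varepsilon j}ft^j$ send a fixed leg of $B^+(x)$ into a set of at most $k$ ports. Two of them agree on it. By rigidity, $ft^d=t^{\varepsilon d}f$ on $N_{[0,\ell-d]}$, for some $1\le d\le k$.

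This rule extends $f$ to a map $g\colon\Gamma\to\Gamma$. Since $\Gamma$ is connected and has no legs, $g$ is surjective. It thus permutes the finitely many orbits of $t^d$, and it is injective on each of them. So $g$ is an automorphism.

Every automorphism is the extension of its own restriction, so it satisfies the commutation rule. This rule and (∗), applied to $g(N_{[0,k!]})$, locate each $g(N_j)$. ∎

**Corollary 3.3** (Alignment). *Let $\rho\colon N_I\to H$ and $\rho'\colon N_J\to H$ be runs with $|J|>\ell$. Suppose that $\rho'(y)$ lies in a slice of $\rho$ more than $2\ell$ slices from both ends. Then there is an automorphism $g$ with $\rho'(y)=\rho(gy)$. Consequently, $\rho'=\rho g$ on every connected subset of $N_J\cap g^{-1}N_I$ that contains $y$.*

*Proof.* Take $\ell+1$ consecutive slices of $\rho'$ that contain $\rho'(y)$. By (∗), they lie in $\rho$ and avoid its end slices. On them, $\rho^{-1}\rho'$ is a run in $\Gamma$. Apply Lemma 3.2 and rigidity. ∎

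### 3.2. Maximal Runs

Given a constant $C$, the *core* $\rho^\circ$ of a run is what remains after removing $C$ slices from each end.

**Lemma 3.4.** *There is a computable $C=C(k)$ such that $|\rho'\setminus\rho|\le C\nu$ whenever a run $\rho'$ meets the core of a maximal run $\rho$.*

*Proof.* Choose $c$ much larger than all the constants so far, and $C$ much larger than $c$. We may assume that $\rho'$ has more than $C$ slices. Let $I=[1,n]$ index $\rho$.

Reparametrize $\rho'$ by the automorphism of Corollary 3.3, and discard $O(\nu)$ nodes at its ends. It becomes a run on some $N_J$ that agrees with $\rho$ on $N_{I\cap J}$, where $J$ contains an index at distance at least $C-O(1)$ from both ends of $I$. The two runs glue to a map $\varphi$ on $N_{I\cup J}$, which is injective on $N_I$ and on $N_J$.

We show that all but $c$ of the slices beyond $n$ are mapped into $\rho$. The other end is symmetric.

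We may assume that $J\supseteq[n-c,n+c]$. By maximality, $\varphi(N_{n+1})$ meets $\varphi(N_j)$ for some $j\in I$. Then $j\notin J$, so $j<n-c$. Align the restriction of $\rho$ to $[j,n]$ with $\rho'$. We obtain an automorphism $h$ that sends $N_{j+i}$ to within $O(1)$ slices of $N_{n+\varepsilon i}$. By rigidity, $\varphi=\varphi h$ on $N_{[j,j+i]}$ for as long as both sides are defined.

If $\varepsilon=-1$, take $i=\lfloor c/4\rfloor$. Then $N_{j+i}$ and $hN_{j+i}$ are disjoint subsets of $N_I$ with the same image. This is impossible.

So $\varepsilon=1$. Every node $z$ in the slices from $n+O(1)$ to $\max J-O(1)$ satisfies $\varphi(z)=\varphi(h^{-1}z)$, with $h^{-1}z\ne z$. Injectivity on $N_J$ forces $h^{-1}z\in N_I$. Hence $\varphi(z)\in\rho$. ∎

### 3.3. The Exponent of Periodicity

**Proposition 3.5.** *Runs in $G$ have length $O_k(1)$, independently of $N$.*

*Proof.* Call a run *long* if it has more than $10C$ slices, and *clean* if it has no cut node. Deleting the slices with cut nodes breaks any run in $G$ into $O(1)$ clean runs. So it suffices to bound the long runs in the values $\sigma(X)$. Counting nodes gives:

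> (†) If $\rho$ is long and $|\rho\setminus\rho'|\le2C\nu$, then $|\rho^\circ\cap\rho'^\circ|\ge|\rho|/3$.

*Selecting runs.* In each $\sigma(X)$, go through the long maximal runs by decreasing length. Select a run if its core is disjoint from the cores already selected. By Lemma 3.4, every long run $\tau$ of $\sigma(X)$ is *covered* by a selected run $\rho$, meaning that $|\tau\setminus\rho|\le C\nu$ and that $\rho$ is at least as long as $\tau$.

The copies of the selected runs in the pieces are the *left runs* and the *right runs* of $G$. Runs on the same side have disjoint cores.

*Matched runs.* A clean left run $\rho$ lies in a right piece, so it is covered by a right run $\rho'$. We choose one and call it the *partner* of $\rho$. Clean right runs have partners in the same way.

Suppose that $\rho'$ is clean too, with partner $\rho''$. Then $|\rho\setminus\rho''|\le2C\nu$, so $\rho''=\rho$ by (†). Hence $\rho$ and $\rho'$ have *exactly the same length*. We call them *matched*. All other left and right runs are *exceptional*.

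*Exceptional runs.* Let $\rho$ be exceptional. Break it into $O(1)$ clean runs, and cover each long one $\tau$ by a run $\rho'$ of the other side. This $\rho'$ is exceptional, since a run matched with it would be $\rho$, by (†) applied to $\tau$. Therefore:

> (‡) All but $O(\nu)$ nodes of an exceptional run lie in the cores of $O(1)$ exceptional runs of the other side.

There are only $O(1)$ exceptional runs. Indeed, a run through a cut node $v$ has $C+1$ consecutive slices that include $v$ and a slice of its core. By Lemma 2.2(3) with $s=\nu$, all of these lie in one set of $O(\nu)$ nodes. Cores on each side are disjoint, so $O(1)$ runs are not clean. Every other exceptional run has one of these as its partner, and its core has at least $\nu$ nodes in that partner. By (‡) and disjointness of cores, there are $O(1)$ of those as well.

*A linear system.* Take a variable $x_\lambda$ for each length $\lambda$ of an exceptional run, and for the greatest length of a selected run. Take a variable $y_{\rho\rho'}$ for each exceptional left run $\rho$ and exceptional right run $\rho'$. For these runs, consider the linear forms
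$$x_{\operatorname{length}\rho}-\sum_{\rho'}y_{\rho\rho'},\qquad x_{\operatorname{length}\rho'}-\sum_{\rho}y_{\rho\rho'}.$$
By (‡), they have bounded values at $x_\lambda=\lambda$ and $y_{\rho\rho'}=\lfloor|\rho^\circ\cap\rho'^\circ|/\nu\rfloor$.

Let $b$ be a sufficiently large bounded number, and suppose that some selected run is longer than the $b'$ of Lemma 2.3. That lemma gives a nonzero vector $(\xi,\eta)$ at which the forms vanish, with $b(\xi,\eta)\le(x,y)$. Put $\xi_\lambda=0$ for all other lengths. Put $\eta_{\rho\rho'}=\xi_\lambda$ for each matched pair of length $\lambda$, and $\eta_{\rho\rho'}=0$ for the remaining pairs. The forms now vanish for *every* left and right run, and
$$|\rho^\circ\cap\rho'^\circ|\ge b\,\eta_{\rho\rho'}\,\nu/3 .$$

*Shortening.* The type of a chain of $j+1$ copies of $N$ is a function of the type of a chain of $j$ copies. So there is a bounded $\pi\ge1$ such that the chains of lengths $j$ and $j+\pi$ have the same type for all $j\ge\pi$. Put $M=k!\,\pi$.

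Consider a pair with $\eta=\eta_{\rho\rho'}>0$. The set $\rho^\circ\cap\rho'^\circ$ has at most $4k$ legs. It contains all but $4k$ of the slices of $\rho$ that it meets, and those it contains form at most $4k$ intervals. For large $b$, it thus contains a stretch of $z=M\eta$ consecutive slices, indexed by $[a,a+z)$, together with a margin of any prescribed bounded length on both sides. On the stretch and its margins, $\rho=\rho'g$ for an automorphism $g$, by Lemma 3.2.

Delete these $z$ slices and join their two neighbours. This shortens $\rho^\circ$ by $z$ slices. It does the same to $\rho'^\circ$. In the coordinates of $\rho'$, what remains is identified with $\Gamma$ by the identity on $gN_{<a}$ and by
$$gt^{-z}g^{-1}=t^{\mp z}$$
on $gN_{\ge a+z}$, and both of these maps are powers of $t$.

Different pairs give disjoint stretches and margins, so we can make all the deletions at once. Seen from either side, the core of every selected run of length $\lambda$ loses $M\xi_\lambda$ slices in every piece where it appears. Shortening the selected cores in this way inside each $\sigma(X)$ therefore solves the equations.

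For large $b$, each shortened core keeps at least $\pi$ slices. So types, and with them the constraints, are preserved. The new solution is smaller, a contradiction. ∎

### 3.4. Bibliography

For words, Lemma 3.2 is a form of the theorem of Fine and Wilf [FW65]. Bounding the exponent of periodicity by a linear system is a step in Makanin's proof [Mak77, KP96]. Schmidt-Schauß and Schulz extended that step to tree contexts [SS98]. Runs of nets can also rotate, reflect and close into rings, which is why we need canonical halves and Lemma 3.4.

## 4. Overlaps

### 4.1. Many Overlaps Give a Run

**Proposition 4.1.** *Let $P$ be a connected net with at most $D$ legs. Each node $v$ of $G$ lies in the image of $O(1)$ occurrences of $P$, independently of $P$.*

*Proof.* We show that sufficiently many occurrences produce a run of any prescribed length, with $k\le D$. Ramsey numbers are computable, so Proposition 3.5 then gives the bound.

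The case $|P|=1$ is trivial. Otherwise, Lemma 2.2(1) splits $P$ into $O(1)$ tiles of size at most $|P|/2$. An occurrence through $v$ restricts to an occurrence through $v$ of one of these tiles, and it is determined by that restriction. So we may assume that $|P|\le|K|/2$, where $K$ is the component of $v$.

*Profiles.* Let $e_1,\dots,e_n$ be distinct occurrences, with images $A_i\ni v$. By rigidity, each port of $G$ is the image of a leg of $P$ under at most $D$ of them. We may therefore assume that no $A_i$ contains a leg of $G$. Moreover, each wire leaves at most $2D$ of the sets $A_i$.

By Ramsey's theorem, we may also assume the following for each leg $u$ of $P$: whether a given end of the wire at $e_i(u)$ lies in $A_j$ depends only on whether $j<i$ or $j>i$. Both ends give the same answers. Otherwise, the wire at $e_1(u)$ or at $e_n(u)$ would leave all the sets. Call these answers $\alpha_u,\beta_u\in\{0,1\}$, for $j<i$ and $j>i$ respectively.

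The *profile* of a node is the binary word that records which $A_j$ contain it. The wire at $e_i(u)$ joins the profiles
$$\alpha_u^{\,i-1}\,1\,\beta_u^{\,n-i}\quad\text{and}\quad\alpha_u^{\,i-1}\,0\,\beta_u^{\,n-i}.$$
Every other wire joins equal profiles.

Suppose that $\alpha_u=\beta_u$ for all $u$. Starting from $v$, we can only reach profiles with at most one zero. Then $(n-1)|K|\le n|P|\le n|K|/2$, which is false for $n\ge3$. So, after possibly reversing the order, the set $U$ of legs with $(\alpha_u,\beta_u)=(0,1)$ is nonempty.

For $3\le j\le n-1$, let $S_j$ be the set of nodes with profile $0^{j-1}1^{n-j+1}$. The only wires that leave $S_j$ are those at $e_{j-1}(U)$, its *inputs*, and those at $e_j(U)$, its *outputs*. Every component of a union $S_{i+1}\cup\dots\cup S_j$ has an input, because it is joined to $v$ inside $A_j$.

*A single strand.* The components of $S_{i+1}\cup\dots\cup S_j$ partition its inputs and outputs, that is, the set $U\sqcup U$. Apply Ramsey's theorem to this colouring of pairs, merge consecutive sets accordingly, and renumber. We obtain occurrences $e_0,\dots,e_n$ and sets $S_1,\dots,S_n$, with $n$ still as large as we like, such that all $S_j$ and all $S_{j-1}\cup S_j$ induce the same partition. The set $S_j$ lies in $A_i$ for $i\ge j$, and it is disjoint from $A_i$ for $i<j$.

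Fix a class of the partition that contains an output. Let $U'$ index its outputs and $U''$ its inputs, so that $U''\neq\emptyset$. Let $Q_j$ be the corresponding component of $S_j$.

The component of $S_{j-1}\cup S_j$ that contains $Q_j$ corresponds to the same class. Every component of $S_{j-1}$ has an input, so it meets $S_{j-1}$ exactly in $Q_{j-1}$. Write it as $Q_{j-1}\cup F_j$, with $F_j\subseteq S_j$. For $2\le j\le n$, we then have:

- the inputs and the outputs of $F_j$ are both indexed by $U'$;
- the subset $Q_j\subseteq F_j$ carries all of its outputs; and
- the set $Q_{j-1}\cup F_j$ is connected.

*The run.* Choose $i$ for which $\nu=|F_i|$ is least, and put $\psi=e_{i-1}e_i^{-1}\colon A_i\to A_{i-1}$. The connected set $\psi(Q_i)$ carries the ports $e_{i-1}(U')$, to which all the inputs of $F_i$ are wired. Hence
$$N=(F_i\setminus Q_i)\cup\psi(Q_i)$$
is connected. Take as its outputs the ports $e_{i-1}(U'')$, which are wired to the input ports of $Q_i$. Take as its inputs the images of these input ports under $\psi$.

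Put $V_0=Q_i$, and put $V_{r+1}=F_i\cup\psi(V_r)$ whenever $V_r\subseteq A_i$. This union is disjoint, since $F_i\cap A_{i-1}=\emptyset$. By induction,
$$V_r=Q_i\sqcup N\sqcup\psi N\sqcup\dots\sqcup\psi^{r-1}N,$$
where $\psi^{r-1}N,\dots,\psi N,N$ is a run. In particular, $V_r$ is connected, with at most $2D$ legs and at most $(r+1)\nu$ nodes.

It remains to see that the iteration continues. Put $\theta=e_ie_n^{-1}$ and $W=\theta(F_2\cup\dots\cup F_n)\subseteq A_i$. The set $V_r$ meets $\theta F_n$, at the ports $e_i(U')$. It cannot leave $W$ through these ports: they lead outside both $A_i$ and $A_{i-1}$, whereas $V_r\subseteq F_i\cup A_{i-1}$.

So, if $V_r\not\subseteq W$, then $V_r$ meets every $\theta F_j$. The $n-2$ connected sets $\theta(Q_{j-1}\cup F_j)$, for $j\ge3$, cover each node at most twice. By crossing, $V_r$ contains all but $4D$ of them. By the choice of $i$, this gives $|V_r|\ge(n-2-4D)\nu$.

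Thus $V_r\subseteq A_i$ whenever $r+1<n-2-4D$, and $G$ has a run of length $n-O(1)$. ∎

### 4.2. Bibliography

For words, it is classical that many overlapping occurrences of a factor force a short period. The proof above uses Ramsey's theorem in place of the linear order of positions.

## 5. Rescaling

### 5.1. Cells

Let $K$ be a largest component of $G$, let $1\le s\le|K|$, and fix an optimal $s$-tiling. No constant in this section depends on $s$.

By Lemma 2.2(1), the component $K$ has $O(|K|/s)$ tiles. So some tile $T^*$ has size at least $s/O(1)$.

Let $d$ be $D$ plus the largest number of ports of an unknown. By Lemma 2.2(2), a connected set with at most $2s$ nodes and $2d$ legs meets at most $r=O(1)$ tiles. *Mark* the tile $T^*$ and all tiles within $r$ steps of a tile that contains a cut node. There are $O(1)$ marked tiles.

List their isomorphism classes, ignoring the numbering of legs, as $P_1,\dots,P_p$, by nonincreasing size. A *copy* is the image of any occurrence of some $P_i$.

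**Definition 5.1** (Cell). For a node $x$ that lies in a copy, let $i(x)$ be the least $i$ such that $x$ lies in a copy of $P_i$. The *cell* of $x$ is the set of nodes $y$ with $i(y)=i(x)$ that lie in exactly the same copies of $P_{i(x)}$ as $x$.

Cells are pairwise disjoint and have at most $s$ nodes. They need not be connected, and they need not cover $G$. A cell is *marked* if it meets a marked tile.

**Lemma 5.2.**

1. *There are $O(1)$ marked cells. They cover the marked tiles, and each has $O(1)$ legs.*
2. *Each $\sigma(X)$ has a subset $Y_X$, its* interior, *with $O(1)$ legs and containing no leg of $\sigma(X)$. In every piece that is a copy of $\sigma(X)$, the interior consists of the same cells and of the same nodes outside all cells.*
3. *The complement in $G$ of the interiors of the left pieces is a union of marked cells. The same holds for the right pieces.*

*Proof.* Let $A$ be a copy of $P_i$. A copy of $P_j$ with $j\le i$ is connected and at least as large as $A$. If it meets $A$, then it equals $A$ or contains a leg of $A$. By Proposition 4.1, there are $O(1)$ such copies.

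These copies determine the cell of each node of $A$, so $A$ meets $O(1)$ cells. Each cell of index $i$ inside $A$ is a Boolean combination of them, so it has $O(1)$ legs. Marked tiles are copies, and this proves (1).

Now work inside $\sigma(X)$. A set is *small* if it is connected, with at most $s$ nodes and $d$ legs. A node is *near* if it lies in a small set that contains a leg of $\sigma(X)$. A node is *remote* if it lies in no small set that contains a near node.

Consider any piece that is a copy of $\sigma(X)$, a node $x$ in it, and a copy $A\subseteq G$ through $x$. Suppose that $A$ contains a leg of the piece. Then the component of $x$ in $A\cap\sigma(X)$ is small and contains such a leg, so $x$ is near.

Therefore, if $x$ is not near, the copies through $x$ in $G$ are exactly the copies through $x$ in $\sigma(X)$, whichever piece we consider. If $x$ is remote, none of these copies contains a near node. So the cell of $x$, if it has one, is the same subset of $\sigma(X)$ in every piece. Let $Y_X$ consist of the remote nodes and their cells.

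A node outside $Y_X$ is not remote. It lies in a connected union of two small sets that contains a cut node, and hence in a marked tile. This proves (3). Finally, every leg of $Y_X$ is wired to a marked cell, so (1) bounds their number. ∎

### 5.2. Comparing Two Scales

**Proposition 5.3** (Rescaling). *The components of $G$ have bounded size.*

*Proof.* At scale $s$, choose nets $a_1,\dots,a_m$, the *letters*, one for each isomorphism class of marked cells. Here isomorphism ignores the numbering of legs, and we fix a numbering for each letter and each interior. The *symmetry group* of a letter is the group of permutations of its legs that are induced by its occurrences in itself.

Write $\sigma(X)=Z_X[Y_X]$, where $Z_X[-]$ is the context around the interior. Contract each interior, and each remaining cell, to a node. By Lemma 5.2, this gives nets $L_e^*$ and $R_e^*$ of bounded size such that, for *any* nets $Y'_X$ with the right numbers of legs,
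$$L_e^*(a,Y')\cong L_e\big(Z_X[Y'_X]\big),\qquad R_e^*(a,Y')\cong R_e\big(Z_X[Y'_X]\big).\tag{1}$$

The *outline* at scale $s$ consists of *(i)* the nets $L_e^*$ and $R_e^*$, *(ii)* the types of the letters and of the interiors, and *(iii)* the symmetry groups of the letters. There are boundedly many outlines.

Suppose that scales $s$ and $\hat s$ have the same outline, and that $|a_i|\le|\hat a_i|$ for all $i$, strictly for some $i$. In $G$, replace every cell of scale $\hat s$ that is isomorphic to some $\hat a_i$ by the letter $a_i$. Since the symmetry groups agree, the choice of isomorphisms does not affect the result. We obtain a net $G'$ with $|G'|<|G|$.

By Lemma 5.2(2), the replacement turns each interior $\hat Y_X$ into one and the same net $Y'_X$ in all pieces. Reading $G'$ from the left and from the right gives
$$L_e^*(a,Y')\cong R_e^*(a,Y').$$
By (1), the values $Z_X[Y'_X]$ solve the equations. By Lemma 1.4, the net $Y'_X$ has the type of $\hat Y_X$, which is the type of $Y_X$. So $Z_X[Y'_X]$ has the type of $\sigma(X)$ and satisfies its constraint. This contradicts minimality.

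Because of $T^*$, the largest letter at scale $s$ has at least $s/c$ nodes, for a bounded integer $c$. Consider the scales $s_j=(c+1)^j$ that do not exceed $|K|$. The largest letter at each of them is larger than all the letters at earlier ones. Hence no two of these scales can have the same outline with the earlier vector of letter sizes coordinatewise at most the later one.

The entries of the $j$th vector are at most $s_j$. The sequences of outlines and vectors with these two properties form a computable, finitely branching tree. By Dickson's lemma, it has no infinite branch. By König's lemma, it is finite, so its height can be computed by exploring it. This bounds $|K|$. ∎

### 5.3. Counting Components

*Proof of Theorem 1.3.* By Proposition 5.3, each $\sigma(X)$ consists of a part of bounded size and of components without legs, taken from a bounded list. Let $z_{X,H}$ count its components isomorphic to the member $H$ of this list.

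Let $l_{e,X}$ and $r_{e,X}$ count the nodes labelled $X$ in $L_e$ and $R_e$. Only $O(1)$ components of $G$ contain a cut node, so each sum
$$\sum_X(l_{e,X}-r_{e,X})\,z_{X,H}$$
is bounded in absolute value. There is a bounded $\pi\ge1$ such that $j$ and $j+\pi$ disjoint copies of any $H$ have the same type for all $j\ge\pi$.

If some $z_{X,H}$ is large, Lemma 2.3 gives a nonzero $\xi$ that annihilates these sums, with $2\pi\xi\le z$. Remove $\pi\xi_{X,H}$ copies of $H$ from each $\sigma(X)$. Both sides of each equation lose the same components, and types are preserved. This contradicts minimality.

So $|G|$ is bounded, and it bounds every $|\sigma(X)|$. The algorithm computes this bound and tries all assignments up to it. ∎

### 5.4. Bibliography

For words, Plandowski and Rytter observed that a minimal solution is governed by its factors near the cuts [PR98]. Plandowski bounded its length by factorizing it at every scale and comparing scales [Pla99]. Our plan follows his. Jeż's recompression [Jeż19] also replaces parts of a solution by letters, but through local rules specific to words and trees. Our cells are built in one step, and the cells of different scales need not be nested.

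## 6. Unbounded Width

### 6.1. Finite Groups as Solutions

**Theorem 6.1.** *There is a polygraph with one object and two generators such that, in its free symmetric monoidal category, it is undecidable whether one equation in one unknown morphism has a solution.*

We use Slobodskoi's theorem [Slo81], in the form of [BW15, Theorem 2.1]: there is a finite presentation $\langle g_1,\dots,g_r\mid\mathcal R\rangle$ for which no algorithm decides whether a given word $u$ is nontrivial in some finite quotient.

*Proof.* Take generators $p\colon I\to A^{\otimes(r+1)}$ and $q\colon A^{\otimes(r+1)}\to I$, with ports $0,\dots,r$.

A *table* is a finite set $V$ with a base point $o$ and partial injections $v\mapsto v\cdot g_i$. Its diagram has nodes $p_v$ and $q_v$ for each $v\in V$, joined along their ports $0$. Port $i$ of $p_v$ is wired to port $i$ of $q_{v\cdot g_i}$ whenever this is defined. The remaining ports are wired to the inputs and outputs of an unknown morphism $X$. Cutting the wire between the ports $0$ of $p_v$ and $q_v$ gives a diagram $T_v(X)\colon A\to A$.

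A table is *admissible* for $u$ if:

1. the paths from $o$ along $u$, along each $g_i^{\pm1}$, and along each relator are defined;
2. the relators return to $o$, and $u$ does not; and
3. these paths visit all of $V$.

There are finitely many admissible tables up to isomorphism, and we can list them. We claim that $u$ is nontrivial in a finite quotient if and only if, for some admissible table, the following equation has a solution:
$$T_o(X)\otimes\dots\otimes T_o(X)\;\doteq\;T_{o\cdot g_1}(X)\otimes\dots\otimes T_{o\cdot g_r}(X).$$

Suppose that $u$ is nontrivial in a finite quotient $Q$. Right multiplication makes $Q$ a table with total operations and base point $1$. Restrict it to the points visited by the paths above, and let $X$ be the rest of its diagram. Left multiplication by $g_i$ identifies the $i$th factors of the equation.

Conversely, take a solution. Let $H$ be the component of the uncut diagram that contains the table. Isomorphisms of diagrams fix the boundary, so they match the parts of the $i$th factors that are connected to it. Closing the cut wire gives an automorphism $\gamma_i$ of $H$ with $\gamma_i(p_o)=p_{o\cdot g_i}$.

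For $p$-nodes of $H$, write $x\cdot g_i=x'$ when port $i$ of $x$ is wired to port $i$ of a $q$-node whose port $0$ is wired to port $0$ of $x'$. These partial injections extend the table and commute with automorphisms. By induction on a word $z$,
$$p_o\cdot z=z(\gamma_1,\dots,\gamma_r)(p_o).$$
By rigidity, the finite group $\operatorname{Aut}(H)$ acts freely on nodes. So the $\gamma_i$ satisfy the relators, and $u(\gamma_1,\dots,\gamma_r)\ne1$. ∎

**Corollary 6.2.** *No computable function of a solvable equation bounds the least width of its solutions.*

*Proof.* Such a function and Corollary 1.5 would decide the problem of Theorem 6.1. ∎

### 6.2. Bibliography

Bridson and Wilton used finite quotients to show that extending partial permutations to free actions of finite groups is undecidable [BW17]. Our tables follow that idea. The additional observation is that an equation between diagrams can force the free action.

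## Conclusions and Further Work

At bounded width, the algebra of monoidal contexts admits a procedure for solving equations, as the algebras of words and trees do. The size of a smallest solution is computably bounded in terms of the equation and the width, while the width itself has no computable bound.

Our bound uses Dickson's lemma, and we claim no complexity estimate beyond computability. It would be interesting to know whether the PSPACE bounds for words and trees extend to each fixed width. We have not treated disequations, or diagrams whose wires may branch, as in Markov and hypergraph categories. In the latter, rigidity fails.
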